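\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}

\title[Boundary a-T-menability without fibred coarse embeddings]{Boundary a-T-menability without fibred coarse embeddings, and uniformly contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finn-Sell proved that a bounded geometry metric space with a fibred coarse embedding into Hilbert space has an a-T-menable boundary groupoid. We replace his hypothesis by a necessary and sufficient one, and we show that the new hypothesis is strictly weaker: the converse of his theorem is false, even for expanders. In fact no property of the boundary groupoid can be proved in ZFC to characterise fibred coarse embeddability, because under the Continuum Hypothesis an embeddable space and a non-embeddable space can have isomorphic boundary groupoids. As an application we construct, for each $d\geq 6$, a uniformly contractible Riemannian metric of bounded geometry on $\R^{d}$ for which the coarse Baum-Connes conjecture fails and its maximal version holds.
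\end{abstract}

\maketitle

\section{Introduction}

Throughout, a \textit{space} is a uniformly discrete metric space with bounded geometry. The coarse Baum-Connes conjecture for a space $X$ asserts that the assembly map
\begin{equation*}
\mu:KX_{*}(X)\longrightarrow K_{*}(C^{*}X)
\end{equation*}
is an isomorphism. Yu proved it for spaces that coarsely embed into Hilbert space \cite{Yu}. Surjectivity fails for certain expanders \cite{HLS}, and counterexamples to injectivity, for both $\mu$ and its maximal version, have recently been announced \cite{OA1,OA2}. It is therefore of interest to know the exact range of the positive results.

Chen, Wang and Yu \cite{CWY} proved the maximal conjecture for spaces with a \textit{fibred coarse embedding} into Hilbert space, a class that contains many expanders. Finn-Sell \cite[Theorem 1]{FS} showed that the boundary groupoid $\partial G(X)=G(X)|_{\partial\beta X}$ of such a space is a-T-menable, and deduced from this both their theorem and the injectivity of $\mu$. For sequences of finite graphs, Willett \cite{W} obtained a-T-menability of $\partial G(X)$ from a formally weaker condition, \textit{asymptotic embeddability}, and Alekseev and Biz \cite{AB} proved that this condition is also necessary. For box spaces all three properties coincide, since each is equivalent to a-T-menability of the group \cite{CWW,FS}. To our knowledge it has remained open whether they coincide in general.

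We first give the optimal form of Finn-Sell's theorem for arbitrary spaces. By \textit{control functions} we mean non-decreasing functions $[0,\infty)\to[0,\infty)$ that tend to infinity.

\begin{theorem}\label{thm:char}
The following are equivalent for a space $X$.
\begin{enumerate}
\item The groupoid $\partial G(X)$ is a-T-menable.
\item There are control functions $\rho_{\pm}$ such that for every $r>0$ there are a finite set $D_{r}\subset X$ and a kernel $k_{r}$ on $X$ with the following property. On every subset of $X\setminus D_{r}$ of diameter at most $r$, the kernel $k_{r}$ is of negative type and $\rho_{-}(d(x,y))\leq k_{r}(x,y)\leq\rho_{+}(d(x,y))$.
\item $X$ is a finite union of subspaces that satisfy (2).
\end{enumerate}
In particular, $\partial G(X)$ is a-T-menable whenever $X$ is a finite union of subspaces that admit fibred coarse embeddings into Hilbert space.
\end{theorem}

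For sequences of finite graphs, the equivalence of (1) and (2) is the theorem of Willett and Alekseev-Biz, and the extension uses known techniques. Our main result is that these conditions are strictly weaker than fibred coarse embeddability.

\begin{theorem}\label{thm:main}
There is a sequence of finite contractible square complexes, with vertex degrees at most $9$, such that the coarse disjoint union $X$ of their vertex sets has the following properties.
\begin{enumerate}
\item The length function of $\partial G(X)$ is of negative type. In particular $\partial G(X)$ is a-T-menable.
\item $X$ has no fibred coarse embedding into Hilbert space, or into any $L^{p}$-space with $1\leq p<\infty$.
\item $X$ is the union of two subspaces that admit fibred coarse embeddings into Hilbert space.
\end{enumerate}
There is also an expander with properties (1) and (2).
\end{theorem}

So the converse of \cite[Theorem 1]{FS} fails, and Willett's condition is strictly weaker than that of Chen, Wang and Yu. Moreover, fibred coarse embeddability is not preserved by finite unions, whereas coarse embeddability is \cite{DG}.

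One could still hope to obtain a converse by strengthening a-T-menability to some other property of the groupoid. The next result rules this out.

\begin{theorem}\label{thm:CH}
Assume the Continuum Hypothesis. Then there are coarse disjoint unions $X$ and $X'$ of finite connected graphs of bounded degree such that $\partial G(X)\cong\partial G(X')$ as topological groupoids, $X$ admits a fibred coarse embedding into Hilbert space, and $X'$ does not. If ZFC is consistent, then the statement that fibred coarse embeddability depends only on the boundary groupoid is independent of ZFC.
\end{theorem}

The idea behind both theorems is that a fibred coarse embedding is a section of a flat bundle, and an expander can carry one only if the bundle has holonomy. We destroy the holonomy by attaching very large discs. This can be done without disturbing the local condition in Theorem \ref{thm:char}.

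Since the resulting complexes are contractible, they can be used to build manifolds. Recall that $M$ is \textit{uniformly contractible} if for every $R$ there is an $S$ such that each ball $B(x,R)$ is null-homotopic in $B(x,S)$.

\begin{theorem}\label{thm:manifold}
For every $d\geq6$ there is a complete, uniformly contractible Riemannian manifold $M$ of bounded geometry, diffeomorphic to $\R^{d}$, such that the assembly map $K_{*}(M)\to K_{*}(C^{*}M)$ is injective but not surjective. The maximal assembly map for $M$ is an isomorphism.
\end{theorem}

The uniformly contractible counterexample of Dranishnikov, Ferry and Weinberger \cite{DFW} does not have bounded geometry. Sapir \cite{Sa} constructed uniformly contractible manifolds of bounded geometry that contain expanders, but we know of no earlier proof that the conjecture fails for a manifold in this class.

Theorem \ref{thm:char} is proved in Section \ref{sect:neg}, Theorems \ref{thm:main} and \ref{thm:CH} in Section \ref{sect:main}, and Theorem \ref{thm:manifold} in Section \ref{sect:apps}.

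\section{Fibred coarse embeddings and the boundary groupoid}

A connected graph or square complex is regarded as a metric space by giving its vertex set the edge path metric. The \textit{coarse disjoint union} of finite spaces $X_{n}$ is $\bigsqcup X_{n}$, with a metric that extends the given ones and satisfies $d(X_{m},X_{n})\to\infty$ as $m+n\to\infty$, $m\neq n$.

\subsection{Fibred coarse embeddings and connections}

\begin{definition}[\cite{CWY}]\label{def:FCE}
Let $B$ be a Banach space. A \textit{fibred coarse embedding} of $X$ into $B$ consists of copies $B_{x}$ of $B$, points $s(x)\in B_{x}$ for $x\in X$, and control functions $\rho_{1},\rho_{2}$, subject to the following requirement. For each $r>0$ there is a finite set $D_{r}$, and for each $C\subset X\setminus D_{r}$ of diameter less than $r$ there are bijective affine isometries $t_{C}(x):B_{x}\to B$, $x\in C$, such that:
\begin{enumerate}
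\item $\rho_{1}(d(x,y))\leq\Vert t_{C}(x)s(x)-t_{C}(y)s(y)\Vert\leq\rho_{2}(d(x,y))$ for $x,y\in C$;
\item $t_{C}(x)t_{C'}(x)^{-1}$ does not depend on $x\in C\cap C'$.
\end{enumerate}
\end{definition}

A \textit{connection} on a graph assigns a copy $B_{x}$ of $B$ to each vertex, and a bijective affine isometry $B_{x}\to B_{y}$ to each oriented edge $(x,y)$, with inverse isometries for opposite orientations. Composing these defines \textit{transport} along paths.

\begin{definition}
A set $A$ of vertices in a connected graph is \textit{$r$-flat} if there are a connection with Hilbert space fibres and a section $s$ such that:
\begin{enumerate}
\item transport is trivial around every closed path of length at most $4r$ that meets $A$;
\item if $x,y\in A$, $d(x,y)\leq r$ and $\tau$ is transport along a geodesic from $x$ to $y$, then
\begin{equation*}
\sqrt{d(x,y)/3}\leq\Vert\tau s(x)-s(y)\Vert\leq2d(x,y).
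\end{equation*}
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:flat}
Let $A_{n}$ be an $n$-flat subset of a finite graph $X_{n}$, where the $X_{n}$ have uniformly bounded degree. Then the subspace $\bigsqcup A_{n}$ of $\bigsqcup X_{n}$ admits a fibred coarse embedding into Hilbert space.
\end{lemma}
\begin{proof}
After adding trivial summands, all fibres are copies of one Hilbert space. Choose $D_{r}$ so that every $C$ of diameter less than $r$ outside $D_{r}$ lies in a single $A_{n}$ with $n\geq r$. Pick $x_{C}\in C$ and let $t_{C}(x)$ be transport along a geodesic from $x$ to $x_{C}$. Condition (1) of Definition \ref{def:FCE} holds because transport around the geodesic triangle $x,y,x_{C}$ is trivial. Condition (2) holds because the same is true of the quadrilateral $x_{C},x,x_{C'},y$ for $x,y\in C\cap C'$.
\end{proof}

In the other direction, a fibred coarse embedding can be untwisted over a simply connected complex.

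\begin{lemma}\label{lem:develop}
Suppose that $X$ has a fibred coarse embedding into $B$, and let $r>2$. Let $Q$ be a simply connected square complex whose vertex set lies in $X\setminus D_{r}$, and suppose that $d_{X}(x,y)=d_{Q}(x,y)$ whenever $d_{Q}(x,y)<r$. Then there is a map $f$ from the vertices of $Q$ to $B$ such that
\begin{equation*}
\rho_{1}(d_{Q}(x,y))\leq\Vert f(x)-f(y)\Vert\leq\rho_{2}(d_{Q}(x,y))\quad\text{whenever }d_{Q}(x,y)<r.
\end{equation*}
\end{lemma}
\begin{proof}
Assign to an edge $(x,y)$ the isometry $t_{C}(y)^{-1}t_{C}(x)$, where $C\subset Q$ is any set of diameter less than $r$ containing $x$ and $y$. By Definition \ref{def:FCE}(2) this does not depend on $C$. Transport from $x$ to $y$ along any path inside such a set $C$ is then $t_{C}(y)^{-1}t_{C}(x)$. In particular transport is trivial around each square, and hence around every closed path. Let $f(x)$ be the transport of $s(x)$ to a base vertex. The estimate is Definition \ref{def:FCE}(1), with $C$ the vertex set of a geodesic from $x$ to $y$.
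\end{proof}

\subsection{The boundary groupoid}

Put $\Delta_{R}=\{(x,y):d(x,y)\leq R\}$. The coarse groupoid is $G(X)=\bigcup_{R}\overline{\Delta_{R}}\subset\beta(X\times X)$. The range and source maps embed each compact open set $\overline{\Delta_{R}}$ in $\beta X\times\beta X$, and the operations are those of the pair groupoid; see \cite{STY} and \cite[Chapter 10]{Roe}. The \textit{boundary groupoid} is
\begin{equation*}
\partial G(X)=\bigcup_{R}\partial\Delta_{R},\qquad\partial\Delta_{R}=\overline{\Delta_{R}}\setminus\Delta_{R}.
\end{equation*}
For $U\subset X$, the groupoid $\partial G(U)$ is the reduction of $\partial G(X)$ to the clopen set $\partial\beta U$.

A kernel $k$ that is bounded on each $\Delta_{R}$ extends continuously to $G(X)$, and we write $\partial k$ for the restriction of this extension to $\partial G(X)$. The \textit{length function} is $\ell=\partial d$. It is continuous and proper.

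\section{Negative type functions at infinity}\label{sect:neg}

A real kernel $k$ is of \textit{negative type} if it is symmetric, vanishes on the diagonal, and satisfies $\sum\sigma_{x}\sigma_{y}k(x,y)\leq0$ for all finitely supported real $\sigma$ with $\sum\sigma_{x}=0$. It is of \textit{positive type} if it is symmetric and $\sum\sigma_{x}\sigma_{y}k(x,y)\geq0$ for all finitely supported real $\sigma$. Squared Hilbert space distances, $\ell^{1}$-metrics and tree metrics are of negative type.

A continuous function $F$ on a groupoid is of negative (or positive) type if the kernel $F(\gamma^{-1}\gamma')$ is so on each range fibre. Following \cite{Tu}, $\partial G(X)$ is \textit{a-T-menable} if it carries a proper function of negative type.

\begin{lemma}\label{lem:dictionary}
Let $k$ be bounded on each $\Delta_{R}$. Then $\partial k$ is of negative type if and only if for all $r,\epsilon>0$ there is a finite set $D$ such that, for every $C\subset X\setminus D$ of diameter at most $r$,
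\begin{equation*}
|k(x,x)|\leq\epsilon,\qquad|k(x,y)-k(y,x)|\leq\epsilon,\qquad\sum\sigma_{x}\sigma_{y}k(x,y)\leq\epsilon\sum\sigma_{x}^{2}
\end{equation*}
for all $x,y\in C$ and all $\sigma:C\to\R$ with sum zero.
\end{lemma}
\begin{proof}
Each $\Delta_{R}$ is a finite union of graphs of partially defined maps. So elements $\gamma_{1},\dots,\gamma_{n}$ with common range $\omega$ can be written as $\gamma_{i}=\lim_{x\to\omega}(x,t_{i}x)$, where the $t_{i}$ move points a bounded distance. Then $\gamma_{i}^{-1}\gamma_{j}=\lim_{x\to\omega}(t_{i}x,t_{j}x)$. Applying the inequalities to $\{t_{1}x,\dots,t_{n}x\}$ and passing to the limit shows that $\partial k$ is of negative type.

Suppose instead that the inequalities fail, for some $r$ and $\epsilon$, on sets $C_{m}$ that leave every finite set. By bounded geometry we may assume that $C_{m}=\{x_{m,1},\dots,x_{m,n}\}$ with $n$ fixed, and that the offending vectors $\sigma$, if any, have norm one. Along a free ultrafilter, the limits $\gamma_{i}=\lim_{m}(x_{m,1},x_{m,i})$ have a common range and show that $\partial k$ is not of negative type.
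\end{proof}

Call a space $U$ \textit{$(R,\epsilon)$-good} if there is a positive type function $h:\partial G(U)\to[0,1]$ that equals $1$ on units, vanishes at infinity, and is at least $1-\epsilon$ on $\partial\Delta_{R}$. As usual, $\partial G(U)$ is a-T-menable if and only if $U$ is $(R,\epsilon)$-good for all $R,\epsilon>0$. Indeed, if $F$ is proper and of negative type, then by Schoenberg's theorem we can take $h=e^{-tF}$ with $t$ small. Conversely, if $h_{n}$ shows that $U$ is $(n,2^{-n})$-good, then $\sum(1-h_{n})$ converges uniformly on compact sets to a proper function of negative type.

The next lemma is a boundary version of the gluing argument of Dadarlat and Guentner \cite{DG}.

\begin{lemma}\label{lem:glue}
Let $0<\epsilon<1$, and let $X=U_{1}\cup U_{2}$ with $d(X\setminus U_{1},X\setminus U_{2})\geq L=2R/\epsilon$. If $U_{1}$ and $U_{2}$ are $(R,\epsilon)$-good, then $X$ is $(R,2\epsilon)$-good.
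\end{lemma}
\begin{proof}
Put $\theta(x)=\frac{\pi}{2}\min\{1,d(x,X\setminus U_{2})/L\}$, $\phi_{1}=\cos\theta$ and $\phi_{2}=\sin\theta$. Then $\phi_{i}$ is supported in $U_{i}$, and on $\Delta_{R}$ we have
\begin{equation*}
\phi_{1}(x)\phi_{1}(y)+\phi_{2}(x)\phi_{2}(y)=\cos(\theta(x)-\theta(y))\geq1-\epsilon.
\end{equation*}
Extend the $\phi_{i}$ continuously to $\beta X$, and extend the given functions $h_{i}$ on $\partial G(U_{i})$ by zero. Then $h(\gamma)=\sum_{i}\phi_{i}(r(\gamma))\phi_{i}(s(\gamma))h_{i}(\gamma)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
(2)$\Rightarrow$(1). Fix $x_{0}$ and write $|x|=d(x,x_{0})$. Choose $0<a_{1}<a_{2}<\cdots$ with $a_{n+1}-a_{n}\geq n$ and $D_{1}\cup\dots\cup D_{n+2}\subset B(x_{0},a_{n}-n)$. Let $\psi_{j}(x)$ be the function of $|x|$ that equals $1$ at $a_{j}$, vanishes at the other $a_{i}$, is affine on each $[a_{i},a_{i+1}]$ and is constant on $[0,a_{1}]$. These functions sum to $1$. Define
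\begin{equation*}
k(x,y)=\sum_{j}\psi_{j}(x)k_{j}(x,y).
\end{equation*}
Let $C$ have diameter at most $r$ and contain a point $z$ with $a_{n}\leq|z|\leq a_{n+1}$, where $n>r+1$. Only the indices $n-1\leq j\leq n+2$ contribute on $C$, and for these $j>r$ and $C\cap D_{j}=\emptyset$. Hence $\rho_{-}(d)\leq k\leq\rho_{+}(d)$ on $C\times C$. On the same set, $k$ differs by at most $2r\rho_{+}(r)/(n-1)$ from the negative type kernel $\sum_{j}\psi_{j}(z)k_{j}$. By bounded geometry and Lemma \ref{lem:dictionary}, $\partial k$ is of negative type. It is proper because $\partial k\geq\rho_{-}(R)$ outside $\partial\Delta_{R}$.

(1)$\Rightarrow$(2). Compare \cite{AB}. Let $F\geq0$ be proper and of negative type. Since $G(X)$ is locally compact and $\sigma$-compact, Tietze's theorem extends $F$ to a non-negative continuous function on $G(X)$. Put $k(x,x)=0$, and $k(x,y)=1+\frac12(F(x,y)+F(y,x))$ for $x\neq y$. When $\sum\sigma_{x}=0$, the constant term contributes $-\sum\sigma_{x}^{2}$ to $\sum\sigma_{x}\sigma_{y}k(x,y)$. So Lemma \ref{lem:dictionary}, with $\epsilon=1$, shows that $k$ is of negative type on all sets of diameter at most $r$ outside a finite set. Define control functions by
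\begin{equation*}
\rho_{+}(t)=t+\sup_{\Delta_{t}}k,\qquad\rho_{-}(t)=\min\bigl\{t,\ \inf\{F(\gamma):\gamma\in\partial G(X),\ \ell(\gamma)\geq t-1\}\bigr\}.
\end{equation*}
If infinitely many pairs in $\Delta_{r}$ satisfied $k<\rho_{-}(d)$, they would be off the diagonal, and a limit point $\gamma$ would satisfy $1+F(\gamma)\leq F(\gamma)$. Thus (2) holds with $k_{r}=k$.

(3)$\Rightarrow$(1). By induction and the above, it suffices to treat $X=X_{1}\cup X_{2}$. Condition (2) is invariant under coarse equivalence, as one sees by pulling back the kernels. So it holds for the $L$-neighbourhood $U_{1}$ of $X_{1}$, for any $L$. Lemma \ref{lem:glue}, with $U_{2}=X_{2}$, shows that $X$ is $(R,2\epsilon)$-good for all $R$ and $\epsilon$.

The implication (2)$\Rightarrow$(3) is trivial. Finally, given a fibred coarse embedding into Hilbert space, the quantity $\Vert t_{C}(x)s(x)-t_{C}(y)s(y)\Vert^{2}$, formed at scale $r+1$, does not depend on $C$. Extended by zero, it is a kernel $k_{r}$ as in (2).
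\end{proof}

\section{Main Theorem}\label{sect:main}

Fix an expander $(Y_{n})$ consisting of connected bipartite $6$-regular graphs, with $Y_{n}$ of girth at least $10n$. A subsequence of the graphs of Lubotzky, Phillips and Sarnak \cite{LPS} will do.

\subsection{Capped complexes}

For an even integer $m\geq10$, put $u=\lfloor m/4\rfloor$ and $v=m/2-u$. The \textit{cap of perimeter $m$} is the boundary of the box $[0,u]\times[0,v]\times[0,3m]$ with the interior of the bottom face removed, tiled by unit squares. It is a disc whose boundary, the \textit{rim}, is a cycle of length $m$. It consists of a \textit{top} face and a cylindrical \textit{side}. A vertex of the side has a \textit{position} $a\in\Z/m$ and a \textit{height} $z\in\{0,\dots,3m\}$. We write $|a-a'|$ for distance in the cycle $\Z/m$.

\begin{definition}
Let $\Theta$ be a finite graph obtained from a path by attaching even cycles, possibly none, at distinct vertices. Let $P$ be the square complex $Y_{n}\times\Theta$. Let $\gamma_{1},\dots,\gamma_{k}$ be embedded cycles in $P$, of lengths $m_{i}\geq10n$, all of whose subpaths of length at most $2n$ are geodesics. The $m_{i}$ are even because $P$ is bipartite. The complex $Q$ obtained by gluing a cap of perimeter $m_{i}$ along each $\gamma_{i}$ is called a \textit{capped complex over $Y_{n}$}.
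\end{definition}

Vertices of $P$ have height $0$. Let $\pi$ be the vertical projection of the sides onto $P$, extended by the identity on $P$. The \textit{lower part} of $Q$ consists of $P$ and the vertices of height at most $2m_{i}$ in the $i$-th cap, for all $i$. The \textit{upper part} of the $i$-th cap consists of its vertices of height at least $m_{i}$. Every set of diameter at most $n$ lies in the lower part or in the upper part of one cap.

The graph $\Theta$ embeds isometrically in a Hamming cube, since edges and even cycles do and the property is preserved by gluing at a vertex. So there is a map $g$ from $\Theta$ to a Hilbert space $H_{\Theta}$ with $\Vert g(\theta)-g(\theta')\Vert^{2}=d_{\Theta}(\theta,\theta')$. Subsets of $Y_{n}$ of diameter at most $n$ embed isometrically in a tree. Hence $d_{P}=d_{Y_{n}}+d_{\Theta}$ is of negative type on sets of diameter at most $n$.

\begin{lemma}\label{lem:local}
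The metric of a capped complex $Q$ over $Y_{n}$ is of negative type on every set $C$ of diameter at most $n$.
\end{lemma}
\begin{proof}
Suppose first that $C$ lies in the upper part of a cap. Geodesics between points of $C$ stay in that cap, so on $C$ the metric $d$ is at least the $\ell^{1}$-metric of $\Z^{3}$. As $u,v>n$, no two points of $C$ lie on opposite faces. The union of two adjacent faces is isometrically embedded in $(\Z^{3},\ell^{1})$. So $d$ equals the $\ell^{1}$-metric on $C$.

Now let $C$ lie in the lower part. For $x,x'\in C$ of heights $z,z'$, write $x\sim x'$ if both heights are positive, the points lie in the same cap, and their positions satisfy $|a-a'|\leq n$. We claim that
\begin{equation}\label{eq:distance}
d(x,x')=d_{P}(\pi x,\pi x')+\begin{cases}|z-z'|&\text{if }x\sim x',\\ z+z'&\text{otherwise.}\end{cases}
\end{equation}
A geodesic from $x$ to $x'$ is too short to reach a top. Among paths that avoid the tops, the shortest one meeting $P$ has length $d_{P}(\pi x,\pi x')+z+z'$. A path that also avoids $P$ stays in one side, and the shortest such path has length $|a-a'|+|z-z'|$. If $x\not\sim x'$, paths of the second kind either do not exist or are longer than $n$. If $x\sim x'$, then $|a-a'|=d_{P}(\pi x,\pi x')$ by the assumption on the $\gamma_{i}$. This proves \eqref{eq:distance}. In particular $\pi(C)$ has diameter at most $n$ in $P$.

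If $x\sim x'\sim x''$ in $C$, then $|a-a''|\leq2n$, and so $|a-a''|=d_{P}(\pi x,\pi x'')\leq n$. Thus $\sim$ is an equivalence relation on the points of $C$ of positive height. Form a tree by joining, at a common origin, one ray for each class. Send each $x$ to the point at distance $z$ along its ray, or to the origin if $z=0$. The last term of \eqref{eq:distance} is the distance in this tree. So $d$ is a sum of two negative type kernels on $C$.
\end{proof}

\begin{lemma}\label{lem:positive}
Let $Q$ be a capped complex over $Y_{n}$.
\begin{enumerate}
\item The lower part of $Q$ is $n$-flat, and so is the union of the upper parts.
\item If there is an integer $p\geq2$ such that every $\gamma_{i}$ projects to zero in $H_{1}(Y_{n};\Z/p)$, then all of $Q$ is $n$-flat.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct an untwisted map for the caps and a twisted section for $P$.

Define $F:Q\to\bigoplus_{i}(\R^{3}\oplus\ell^{2}(\Z/m_{i}))$ to be zero on $P$. On the $i$-th cap, write $m=m_{i}$ and let $F$ take the following value in the $i$-th summand at the vertex $(\xi,z)\in\Z^{2}\times\Z$:
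\begin{equation*}
F(\xi,z)=\bigl(\min\{1,z/m\}\,\xi,\ z,\ 1_{J}\bigr).
\end{equation*}
Here $J=\{a,a+1,\dots,a+z-1\}$ if $z<m$ and the vertex has position $a$, and $J=\Z/m$ if $z\geq m$. The formula gives zero on the rim. Since $\Vert\xi\Vert\leq m/2$, we have $\Vert F(x)-F(x')\Vert^{2}\leq3$ for adjacent vertices.

Let $d(x,x')\leq n$. If both points lie in upper parts, they lie in the same cap and $d(x,x')$ is their $\ell^{1}$-distance. Therefore
\begin{equation}\label{eq:upper}
\Vert F(x)-F(x')\Vert^{2}\geq d(x,x')/3.
\end{equation}
With the trivial connection, this proves that the union of the upper parts is $n$-flat. If both points lie in the lower part, then
\begin{equation}\label{eq:lower}
\Vert F(x)-F(x')\Vert^{2}\geq d(x,x')-d_{P}(\pi x,\pi x').
\end{equation}
By \eqref{eq:distance}, the height coordinates alone give this, unless the points have positive height in the same cap and $|a-a'|>n$. In that case $z,z'\leq n$, so the two sets $J$ are disjoint and contribute $z+z'$.

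The twisted section is a variant of the homology cover construction of \cite{AGS}. Orient the set $E$ of edges of $Y_{n}$, and let $\zeta=e^{2\pi i/p}$, taking $p=2$ for part (1). Use the fibre $H_{0}=\ell^{2}(E;\mathbb{C})\oplus H_{\Theta}$, regarded as a real Hilbert space. An oriented edge $e\times\{\theta\}$ of $P$ acts by multiplying the $e$-coordinate by $\zeta$, and edges in the $\Theta$-direction act trivially. Put $s_{0}(y,\theta)=(w,g(\theta))$, where $w$ is the constant function $|1-\zeta|^{-1}$ on $E$. Pull the connection and the section back to the sides by $\pi$.

A closed path of length at most $4n$ that avoids the tops projects to a null-homotopic path in $Y_{n}$, so it has trivial transport. A geodesic in $Y_{n}$ uses each edge at most once. It follows that, for $x,x'$ in the lower part with $d(x,x')\leq n$,
\begin{equation}\label{eq:twisted}
\Vert\tau s_{0}(x)-s_{0}(x')\Vert^{2}=d_{P}(\pi x,\pi x').
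\end{equation}
Put $s=s_{0}\oplus F$, with the trivial connection on the second summand. Then $s$ changes by at most $2$ along each edge, and \eqref{eq:lower} and \eqref{eq:twisted} give the required lower bound. Extending the data arbitrarily over the tops proves (1).

In case (2), transport around each rim is trivial. The connection therefore identifies all the fibres over a given side with one copy of $H_{0}$. Use this copy, with trivial transport, over the top as well. A closed path of length at most $4n$ either avoids the tops or lies in one cap, so it has trivial transport.

In this trivialisation, the value of $s_{0}$ at position $a$ is a vector $w_{a}$ with $\Vert w_{a}-w_{a+1}\Vert\leq1$. Hence $\Vert w_{a}-w_{0}\Vert\leq m/2$. Redefine $s_{0}$ to be $w_{0}$ on the top and
\begin{equation*}
(1-\lambda)w_{a}+\lambda w_{0},\qquad\lambda=\max\{0,z/m-2\},
\end{equation*}
on the side. This leaves $s_{0}$ unchanged on the lower part, and it still changes by at most $1$ along each edge. Now \eqref{eq:upper}, \eqref{eq:lower} and \eqref{eq:twisted}, applied to $s_{0}\oplus F$, show that $Q$ is $n$-flat.
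\end{proof}

\begin{lemma}\label{lem:negative}
Let $Q_{n}$ be a simply connected capped complex over $Y_{n}$, for each $n$. Suppose that a space $X$ contains the vertex sets of the $Q_{n}$ as disjoint subsets, and that $d_{X}=d_{Q_{n}}$ on pairs with $d_{Q_{n}}\leq n$. Then $X$ has no fibred coarse embedding into an $L^{p}$-space, $1\leq p<\infty$.
\end{lemma}
\begin{proof}
Since $(Y_{n})$ is an expander, there is a constant $c_{p}$ such that for every $n$ and every $f:Y_{n}\to L^{p}$, the average of $\Vert f(y)-f(y')\Vert^{p}$ over all pairs is at most $c_{p}$ times its average over edges \cite{Ma}.

Suppose that an embedding exists. Put $A=(3c_{p})^{1/p}\rho_{2}(1)$, choose an integer $j\geq2$ with $\rho_{1}(j)>2A$, and let $r=j+1$. Take $n\geq r$ so large that $Q_{n}$ misses $D_{r}$. Let $f$ be the map of Lemma \ref{lem:develop}, restricted to a copy $Y_{n}\times\{\theta\}$ of $Y_{n}$. By \eqref{eq:distance}, distances at most $n$ in this copy agree with those in $Q_{n}$.

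The map $f$ changes by at most $\rho_{2}(1)$ along each edge. By the inequality above and Markov's inequality, it sends at least two thirds of the vertices of $Y_{n}$ into one ball of radius $A$. Join two vertices of $Y_{n}$ when their distance is exactly $j$. By the girth assumption the resulting graph is regular of degree $6\cdot5^{j-1}$, so an independent set contains at most half of its vertices. Hence there are $y,y'$ at distance $j$ with $\Vert f(y)-f(y')\Vert\leq2A<\rho_{1}(j)$. This contradicts Lemma \ref{lem:develop}.
\end{proof}

\subsection{The counterexamples}\label{sect:examples}

Choose a spanning tree of $Y_{n}$, and let $c_{1},\dots,c_{b}$ be the embedded cycles determined by the remaining edges. Up to conjugacy they form a free basis of $\pi_{1}(Y_{n})$. By the girth assumption they have length at least $10n$, and their subpaths of length at most $2n$ are geodesics.

\begin{proof}[Proof of Theorem \ref{thm:main}]
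Let $\Theta$ be the path with vertices $0,\dots,b$. Let $Q_{n}$ be obtained from $Y_{n}\times\Theta$ by capping the cycles $c_{j}\times\{j\}$. These cycles are disjoint, so all degrees are at most $6+2+1=9$. Collapsing $\Theta$ and then the spanning tree shows that $Q_{n}$ is homotopy equivalent to a wedge of discs. So it is contractible.

Let $X=\bigsqcup Q_{n}$. Property (1) follows from Lemmas \ref{lem:local} and \ref{lem:dictionary}, property (2) from Lemma \ref{lem:negative}, and property (3) from Lemmas \ref{lem:positive}(1) and \ref{lem:flat}.

To obtain an expander, choose $m=m(n)\geq n$ so large that $Y_{m}$ contains vertices $y_{x}$, indexed by the vertices $x$ of $Q_{n}$, at mutual distances greater than $10n$. Let $Q_{n}^{+}$ be the graph formed from the $1$-skeleton of $Q_{n}$ and a disjoint copy of $Y_{m}$ by joining each $x$ to $y_{x}$. If a real function $f$ on $Q_{n}^{+}$ has mean zero on $Y_{m}$, then
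\begin{equation*}
\sum_{Q_{n}^{+}}f^{2}\leq3\sum_{Y_{m}}f^{2}+2\sum_{x\in Q_{n}}(f(x)-f(y_{x}))^{2}.
\end{equation*}
The right side is at most a uniform constant times the sum of the squared differences of $f$ along edges. Since every function has mean zero on $Y_{m}$ after subtracting a constant, $(Q_{n}^{+})$ is an expander.

The $3n$-neighbourhood of $Q_{n}$ in $Q_{n}^{+}$ consists of $Q_{n}$ with a tree attached at each vertex. So Lemma \ref{lem:negative} applies and gives (2). Let $C\subset Q_{n}^{+}$ have diameter at most $n$. If some point of $C$ is more than $2n$ from $Q_{n}$, then all geodesics between points of $C$ lie in $Y_{m}$, and $C$ embeds isometrically in a tree. Otherwise these geodesics lie in the $3n$-neighbourhood of $Q_{n}$. The metric on $C$ is then the sum of $d_{Q_{n}}$, evaluated on nearest points of $Q_{n}$, and the metric of the tree obtained by collapsing $Q_{n}$. In both cases it is of negative type, using Lemma \ref{lem:local} in the second. This gives (1).
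\end{proof}

\subsection{Can another property of the boundary groupoid give a converse?}

We now construct two capped complexes that first order statements about sets of vertices cannot distinguish, although one is $n$-flat and the other is simply connected. Passing from such a pair to an isomorphism at infinity by saturation is a known method. Brian and Farah \cite{BF} used the Continuum Hypothesis to obtain isomorphic uniform Roe coronas for spaces that are not coarsely equivalent. The last part of the proof below is an elementary analogue of the rigidity results of \cite{BFV}.

We use the following facts about reduced products $\prod\mathfrak{B}_{n}/\mathrm{Fin}$ of structures in a finite language.
\begin{itemize}
\item For each sentence $\varphi$ there are finitely many sentences $\psi_{j}$ such that the truth of $\varphi$ in the reduced product depends only on the sets $\{n:\mathfrak{B}_{n}\models\psi_{j}\}$ modulo finite sets. This is the Feferman-Vaught theorem \cite[Section 6.3]{CK}.
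\item The reduced product is $\aleph_{1}$-saturated \cite{JO}.
\item Elementarily equivalent saturated structures of the same cardinality are isomorphic \cite[Section 5.1]{CK}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:CH}]
\textit{Step 1: the complexes.} Fix $n$, and let $c_{1},\dots,c_{b}$ be as in Section \ref{sect:examples}. For a prime $p$, let $\Theta_{p}$ be the path $0,\dots,b$ with a cycle $C_{j}$ of length $p|c_{j}|$ attached at each vertex $j\geq1$. In $Y_{n}\times C_{j}$ consider two embedded cycles. The first is $\alpha_{j}=\{y_{j}\}\times C_{j}$, for some vertex $y_{j}$. The second, $\beta_{j}$, alternates between a step along $c_{j}$ and a step along $C_{j}$. It closes after going $p$ times around $c_{j}$ and once around $C_{j}$. Subpaths of length at most $2n$ in either cycle are geodesics, because both of their projections are.

Let $W_{p}$ be $Y_{n}\times\Theta_{p}$ with all the $\alpha_{j}$ and $\beta_{j}$ capped. For primes $p$ and $q$, form $W_{p,q}$ from disjoint copies of $W_{p}$ and $W_{q}$ by inserting $Y_{n}\times[0,1]$ between their two copies of $Y_{n}\times\{0\}$. This is a capped complex over $Y_{n}$ with degrees at most $12$.

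By Lemma \ref{lem:positive}(2), $W_{p,p}$ is $n$-flat. In $W_{p,q}$, the caps on the $\alpha_{j}$ kill the second factor of $\pi_{1}(Y_{n})\times\pi_{1}(\Theta)$. The caps on the $\beta_{j}$ then impose the relations $c_{j}^{p}=c_{j}^{q}=1$. So $W_{p,q}$ is simply connected when $p\neq q$.

\textit{Step 2: the choice of primes.} Properly colour the edges of each $W_{p}$ with $13$ colours, using Vizing's theorem. Let $\sigma_{i}$ be the involution that exchanges the ends of each edge of colour $i$. Let $\mathfrak{A}_{p}$ be the structure whose elements are the sets of vertices of $W_{p}$, with the relations
\begin{equation*}
A\subset B,\qquad\sigma_{i}A\subset B\ \ (1\leq i\leq13),\qquad A\setminus(Y_{n}\times\{0\})\subset B,\qquad(y,0)\in A\ \ (y\in Y_{n}).
\end{equation*}
This finite relational language does not depend on $p$. Up to equivalence it has only finitely many sentences of quantifier rank at most $n$. So there are primes $p\neq q$ such that $\mathfrak{A}_{p}$ and $\mathfrak{A}_{q}$ agree on all of them. Put $X_{n}=W_{p,p}$ and $X_{n}'=W_{p,q}$. By Lemmas \ref{lem:flat} and \ref{lem:negative}, $X=\bigsqcup X_{n}$ admits a fibred coarse embedding into Hilbert space and $X'=\bigsqcup X_{n}'$ does not.

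Give the edges joining the two halves a new colour $0$. Let $\mathfrak{B}_{n}$ and $\mathfrak{B}_{n}'$ be the power sets of $X_{n}$ and $X_{n}'$, with the relations $A\subset B$ and $\sigma_{i}A\subset B$ for $0\leq i\leq13$. Each of these relations is determined by the relations displayed above, evaluated on the intersections of $A$ and $B$ with the two halves. The second player therefore wins the $n$-round Ehrenfeucht-Fra\"{\i}ss\'e game between $\mathfrak{B}_{n}$ and $\mathfrak{B}_{n}'$, by copying moves on the first half and using a winning strategy for $(\mathfrak{A}_{p},\mathfrak{A}_{q})$ on the second. Thus $\mathfrak{B}_{n}$ and $\mathfrak{B}_{n}'$ agree on sentences of quantifier rank at most $n$. Their language does not depend on $n$.

\textit{Step 3: the isomorphism.} By the facts quoted above, the two reduced products are elementarily equivalent and $\aleph_{1}$-saturated. Both have cardinality $2^{\aleph_{0}}$, so under the Continuum Hypothesis they are isomorphic. An isomorphism between them is an isomorphism of Boolean algebras $\mathcal{P}(X)/\mathrm{Fin}\to\mathcal{P}(X')/\mathrm{Fin}$ that intertwines the $\sigma_{i}$. Stone duality gives a homeomorphism $h:\partial\beta X\to\partial\beta X'$ that also intertwines them.

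In each space, $\Delta_{R}$ differs by a finite set from the union of the graphs of the words of length at most $R$ in the $\sigma_{i}$. So $\partial\Delta_{R}$ is the union of the graphs of the same words on the boundary. Hence $h\times h$ maps each $\partial\Delta_{R}$ homeomorphically onto its counterpart, and is an isomorphism $\partial G(X)\to\partial G(X')$.

\textit{Step 4: independence.} The Continuum Hypothesis is consistent relative to ZFC. By a theorem of Shelah \cite{Sh}, so is the statement that every homeomorphism of $\partial\beta\mathbb{N}$ is induced by a bijection between cofinite sets. Assume this statement, and let $X,X'$ be any infinite spaces with isomorphic boundary groupoids. The isomorphism has the form $h\times h$, where $h$ is induced by a bijection $f$ between cofinite subsets of $X$ and $X'$.

Given $R$, compactness provides an $S$ such that $\partial\Delta_{R}$ is mapped into $\partial\Delta_{S}$. Suppose that there were infinitely many pairs $(x_{k},y_{k})\in\Delta_{R}$ with $d(fx_{k},fy_{k})>S$. After passing to a subsequence, $d(fx_{k},fy_{l})>S$ for all $k$ and $l$. The clopen set $\overline{\{fx_{k}\}}\times\overline{\{fy_{k}\}}$ then misses $\overline{\Delta_{S}}$. But it contains the image of any limit point of the pairs $(x_{k},y_{k})$, which is a contradiction.

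So $f$ maps each $\Delta_{R}$ into some $\Delta_{S'}$. The same holds for $f^{-1}$, and $f$ is a bijective coarse equivalence. The data of Definition \ref{def:FCE} can be carried across $f$ after changing the control functions, and finite sets play no role in that definition. Hence in Shelah's model $X$ admits a fibred coarse embedding if and only if $X'$ does.
\end{proof}

\section{Applications}\label{sect:apps}

\subsection{Assembly maps}

An operator $T\in C^{*}X$ is a \textit{ghost} if $\Vert T_{xy}\Vert\to0$ as $(x,y)\to\infty$. The ghosts form an ideal $I_{G}$ containing the compact operators $\K$. We use the following known result.

\begin{proposition}[\cite{FSW}, {\cite[Section 5.1]{FS}}]\label{prop:assembly}
Suppose that $\partial G(X)$ is a-T-menable. Then the maximal coarse assembly map for $X$ is an isomorphism, and $\mu$ is injective. If $\mu$ is also surjective, then $K_{*}(\K)\to K_{*}(I_{G})$ is an isomorphism.\qed
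\end{proposition}

In \cite{FS} these conclusions are stated for fibred coarsely embeddable spaces. The proofs use the embedding only to know that $\partial G(X)$ is a-T-menable, so that the boundary assembly maps are isomorphisms by Tu's theorem \cite{Tu}. They therefore apply to every space in Theorem \ref{thm:char}.

\subsection{A uniformly contractible manifold}

Let $Q_{n}$ be the contractible complexes of Section \ref{sect:examples}. Form a complex $Z$ from the ray $[0,\infty)$, with integer vertices, by joining the vertex $n^{2}$ to one vertex of $Q_{n}$ with an edge $e_{n}$. Gluing at a vertex preserves negative type, so by Lemma \ref{lem:local} the vertex set $Z^{(0)}$ satisfies Theorem \ref{thm:char}(2) with $k_{r}=d$.

\begin{lemma}\label{lem:Z}
The complex $Z$ is uniformly contractible.
\end{lemma}
\begin{proof}
Fix an integer $R\geq1$. It suffices to contract the subcomplexes spanned by $R$-balls about vertices, within sets of uniformly bounded diameter. Since $Z$ is contractible, we may ignore finitely many of these. Each remaining one is either a tree, or a ball of radius at most $R$ in some $Q_{n}$, $n\geq10R$, with at most one tree attached. So consider the $R$-ball about a vertex $x$ in such a $Q_{n}$.

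If $x$ has height at most $R$, slide the ball down the sides into $P$. It lands in the product of an $R$-ball in $Y_{n}$, which is a tree, with an interval of length at most $2R$. This product is contractible.

If $x$ has height greater than $R$, the ball lies in the intersection of a cap with the cube of side $2R$ centred at $x$. This cube does not meet two opposite faces. The intersection is thus a union of at most three convex sets with a common point, and is contractible.
\end{proof}

Fix $d\geq6$. We thicken $Z$ to a $d$-manifold using finitely many local models. Triangulate $Z$ by adding diagonals, and colour its vertices with finitely many colours so that distinct vertices at distance at most $2$ have different colours. This defines a simplicial map, injective on closed stars, from $Z$ to the $2$-skeleton $\Lambda$ of a simplex. Embed $\Lambda$ linearly in $\R^{d}$ and take its standard handle neighbourhood, which has one $i$-handle for each $i$-simplex. For each simplex of $Z$ take a copy of the handle of its image, and attach it to the handles of its faces as in the model. Injectivity on stars ensures that the attaching regions of handles of equal index are disjoint. Call the resulting manifold $N$.

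Only finitely many local configurations of handles occur. Round the corners, and choose a Riemannian metric that is a product near $\partial N$, by rules that depend only on these configurations. Then $N$ and $\partial N$ are complete and have bounded geometry. The inclusion $Z\subset N$ is a quasi-isometry, and $N$ deformation retracts onto $Z$ with tracks of uniformly bounded diameter.

Now attach an expanding collar:
\begin{equation*}
M=N\cup(\partial N\times[0,\infty)),\qquad\text{with metric }dt^{2}+w(t)^{2}g_{\partial N}\text{ on the collar}.
\end{equation*}
Here $w$ is smooth and non-decreasing, equals $1$ near $0$, and equals $e^{t}$ for $t\geq1$. Extend $t$ by zero on $N$. The vertical retraction $M\to N$ is $1$-Lipschitz, so $N$ is isometrically embedded. If $t\geq R+1$, a path of length at most $R$ from $(u,t)$ stays at level at least $t-R$. Hence
\begin{equation}\label{eq:cone}
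d((u,t),(u',t'))\leq R\quad\Longrightarrow\quad|t-t'|\leq R\ \text{ and }\ d_{\partial N}(u,u')\leq Re^{R-t}.
\end{equation}

\begin{lemma}\label{lem:M}
The manifold $M$ is complete, has bounded geometry, is uniformly contractible, and is diffeomorphic to $\R^{d}$.
\end{lemma}
\begin{proof}
Completeness is clear. Since $w\geq1$ and each $w^{(k)}/w$ is bounded, the curvature and its covariant derivatives are bounded. Unit balls have volume bounded below, so the injectivity radius is bounded below.

Consider a ball $B(x,R)$. If $t(x)$ exceeds a constant depending only on $R$, then $Re^{R-t(x)}$ is less than the injectivity radius of $\partial N$. By \eqref{eq:cone}, the ball then lies in the product of a disc and an interval, and this product lies in $B(x,R+Re^{R})$. Otherwise, push the ball vertically into $N$, retract it into $Z$, and apply Lemma \ref{lem:Z}. All the tracks are bounded in terms of $R$. So $M$ is uniformly contractible.

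The handles belonging to $Q_{n}$ form a compact contractible manifold $N_{n}$. They have index at most $2$, so $N_{n}$ is built from its boundary by handles of index at least $d-2\geq4$. Thus $\partial N_{n}$ is connected and simply connected, and $N_{n}$ is a disc by the $h$-cobordism theorem \cite[Section 9]{Mi}. So $N$ is obtained from $D^{d-1}\times[0,\infty)$ by a locally finite family of boundary connected sums with discs. Its interior, which is diffeomorphic to $M$, is $\R^{d}$.
\end{proof}

Let $X\subset M$ be a uniformly discrete, coarsely dense subset containing $Z^{(0)}$. Put
\begin{equation*}
X_{\leq S}=\{x\in X:t(x)\leq S\},\qquad X_{\geq S}=\{x\in X:t(x)\geq S\}.
\end{equation*}
The next lemma begins with the averaging argument used to prove property A for trees and hyperbolic spaces.

\begin{lemma}\label{lem:collar}
The groupoid $\partial G(X)$ is a-T-menable. Moreover, every ghost in $C^{*}X$ is a norm limit of ghosts each supported in some $X_{\leq S}\times X_{\leq S}$.
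\end{lemma}
\begin{proof}
By bounded geometry there is a map $\eta$ from $M$ to the probability measures on $X$ that is $c$-Lipschitz for the $\ell^{1}$-norm, for some $c$, with $\eta(x)$ supported uniformly close to $x$. Fix $R>0$ and $0<\epsilon<1$. Given $l>0$, put $S=l+R+1$, and for $x=(u,t)\in X_{\geq S}$ define
\begin{equation*}
\nu_{x}=\frac1l\int_{0}^{l}\eta(u,t-s)\,ds.
\end{equation*}
Let $y=(u',t')\in X_{\geq S}$ be within $R$ of $x$. By \eqref{eq:cone}, the points $(u,t-s)$ and $(u',t-s)$ are within $Re^{R-s}$ of each other. Therefore
\begin{equation*}
\Vert\nu_{x}-\nu_{y}\Vert_{1}\leq(cRe^{R}+2R)/l.
\end{equation*}
The kernel $h(x,y)=\langle\sqrt{\nu_{x}},\sqrt{\nu_{y}}\rangle$ on $X_{\geq S}$ is of positive type, equals $1$ on the diagonal, and has finite propagation. For large $l$ it is at least $1-\epsilon$ on $\Delta_{R}$, and so $U_{2}=X_{\geq S}$ is $(R,\epsilon)$-good.

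The set $U_{1}=X_{\leq S+2R/\epsilon}$ is coarsely equivalent to $Z^{(0)}$, so it is $(R,\epsilon)$-good by Theorem \ref{thm:char}. By Lemma \ref{lem:glue}, $X$ is $(R,2\epsilon)$-good. As $R$ and $\epsilon$ were arbitrary, $\partial G(X)$ is a-T-menable.

With $\phi_{1},\phi_{2}$ as in the proof of Lemma \ref{lem:glue}, put
\begin{equation*}
k(x,y)=\phi_{1}(x)\phi_{1}(y)+\phi_{2}(x)\phi_{2}(y)h(x,y).
\end{equation*}
This kernel is of positive type on all of $X$, equals $1$ on the diagonal, and is at least $1-2\epsilon$ on $\Delta_{R}$. Schur multiplication by $k$ is therefore a contraction. As $R\to\infty$ and $\epsilon\to0$, these contractions converge in norm to the identity on each finite propagation operator, and hence on each element of $C^{*}X$. The image of a ghost $T$ is $\phi_{1}T\phi_{1}$ plus a ghost of finite propagation. The first term is a ghost supported in $U_{1}\times U_{1}$. The second is compact, so it is a limit of finitely supported operators.
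\end{proof}

The last step adapts the trace argument of Higson for expanders; see \cite{HLS}.

\begin{lemma}\label{lem:ghost}
The map $K_{0}(\K)\to K_{0}(I_{G})$ is not surjective.
\end{lemma}
\begin{proof}
Assign to each point of $X$ a nearest vertex of $Z$. Let $\chi_{n}$ be the characteristic function of the set of points assigned to $Q_{n}$. We claim that for every ghost $T$, the operators $\chi_{n}T\chi_{n}$ are compact and $\Vert[\chi_{n},T]\Vert\to0$.

By Lemma \ref{lem:collar} we may assume that $T$ is supported in $X_{\leq S}\times X_{\leq S}$. The support of $\chi_{n}$ meets $X_{\leq S}$ in a finite set, which gives compactness. Choose a finite propagation operator $T'$, supported in the same set, with $\Vert T-T'\Vert<\delta$. The edge $e_{n}$ separates $Q_{n}$ from the rest of $Z$. So $[\chi_{n},T']$ is supported in $B_{n}\times B_{n}$, where $B_{n}$ is a ball about $e_{n}$ whose radius does not depend on $n$. Hence
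\begin{equation*}
\Vert[\chi_{n},T]\Vert\leq4\delta+2\Vert1_{B_{n}}T1_{B_{n}}\Vert.
\end{equation*}
The last term tends to zero because $T$ is a ghost. This proves the claim.

It follows that $T\mapsto(\chi_{n}T\chi_{n})_{n}$ defines a $*$-homomorphism $I_{G}\to\prod\K/\bigoplus\K$, which vanishes on compact operators. Since $(Y_{n})$ is an expander, the projection onto the span of the characteristic functions of the sets $Y_{n}\times\{0\}\subset Q_{n}$ is a continuous function of their graph Laplacian. Its tensor product with a rank one projection is a ghost projection in $C^{*}X$. The image of this projection is a sequence of rank one projections. Its class is the non-zero element $(1,1,\dots)$ of
\begin{equation*}
K_{0}\Bigl(\prod\K\big/\bigoplus\K\Bigr)=\prod\Z\big/\bigoplus\Z.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
The geometric assertions are Lemma \ref{lem:M}. Since $M$ is uniformly contractible and has bounded geometry, the natural map $K_{*}(M)\to KX_{*}(M)$ is an isomorphism \cite{HR}. The assembly maps of $M$ are thus identified with those of $X$. By Lemma \ref{lem:collar} and Proposition \ref{prop:assembly}, the maximal one is an isomorphism and $\mu$ is injective. By Lemma \ref{lem:ghost} and the same proposition, $\mu$ is not surjective.
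\end{proof}

\begin{remark}
The space $Z^{(0)}$ has no fibred coarse embedding into Hilbert space, by Lemma \ref{lem:negative}, so \cite[Theorem 1]{FS} could not replace Theorem \ref{thm:char} in this argument. In view of Theorem \ref{thm:main}(3), one may ask whether every space with a-T-menable boundary groupoid is a finite union of fibred coarsely embeddable subspaces. We have not been able to decide this.
\end{remark}

\end{document}
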